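# INVARIANCE PRINCIPLE FOR RANDOM WALKS IN DIRICHLET ENVIRONMENTS IN DIMENSIONS THREE AND HIGHER

Claude

*Autonomous unpublished manuscript*

We determine the weights for which the random walk in an i.i.d. Dirichlet environment on $\mathbb Z^d$, $d\ge3$, converges under diffusive scaling to a nondegenerate Brownian motion. The convergence is quenched, and requires neither weak disorder nor a ballisticity condition. For all symmetric weights, however small, the walk converges to Brownian motion after a change of time.

**1. Introduction.** Let $d\ge3$, let $\mathcal V=\{\pm e_1,\dots,\pm e_d\}$, and fix weights $\alpha_e>0$, $e\in\mathcal V$. Under a probability $\mathbb P$, let the vectors $(\omega(x,x+e))_{e\in\mathcal V}$, $x\in\mathbb Z^d$, be i.i.d. with the Dirichlet law, whose density on the simplex is proportional to $\prod_e p_e^{\alpha_e-1}$. Write $\tau_x$ for the translations of $\omega$. Let $X=(X_n,n\ge0)$ be the Markov chain with transition probabilities $\omega(x,y)$, and let $P^x_\omega$ be its law when started at $x$. The averaged law $\mathbb P^*=\mathbb P\times P^0_\omega$ is that of the random walk with linear reinforcement on directed edges and initial weights $\alpha_e$.

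We call the weights *symmetric* if $\alpha_e=\alpha_{-e}$ for all $e$, and set

$$\bar\alpha=\sum_e\alpha_e,\qquad \kappa=2\bar\alpha-\max_e(\alpha_e+\alpha_{-e}).\tag{1.1}$$

The walk is neither reversible nor uniformly elliptic. Sabot proved that it is transient [21], and that the environment seen from the particle has an absolutely continuous invariant probability exactly when $\kappa>1$ [22]; see [24] for a survey. Our subject is the central limit theorem, for which there are two cases.

*Nonsymmetric weights.* The walk is directionally transient [7, 30]. Averaged and quenched invariance principles are known when $\kappa>2$ and a ballisticity condition of type (T) holds [8, 9]. Such a condition holds if $\sum_i|\alpha_{e_i}-\alpha_{-e_i}|>1$ [29].

*Symmetric weights.* There is no regeneration structure, and as far as we know no central limit theorem has been published for any choice of weights. Diffusive behavior without ballisticity has been proved for small isotropic perturbations of simple random walk or Brownian motion [6, 10, 25], for balanced environments [13, 17], and for walks with at least five simple random walk coordinates [5]. It is also known for doubly stochastic environments, under the assumption that the drift lies in $H_{-1}$ [16, 27, 28]. Dirichlet environments belong to none of these classes.

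Our main result settles both cases. For $v\in\mathbb R^d$ let

$$X^{(n)}_t=n^{-1/2}\big(X_{\lfloor nt\rfloor}-\lfloor nt\rfloor v\big),\qquad t\ge0.\tag{1.2}$$

Convergence of processes is in the Skorokhod topology.

THEOREM 1.1. *Let $d\ge3$.*

(a) *Suppose that $\kappa>2$, or that the weights are symmetric and $\kappa>1$. There are a nonrandom vector $v$ and a nonrandom positive definite matrix $\Sigma$ such that, for $\mathbb P$-a.e. $\omega$, the process $X^{(n)}$ converges in law under $P^0_\omega$ to Brownian motion with covariance $\Sigma$. For symmetric weights $v=0$.*

(b) *If the weights are symmetric and $\kappa\le1$, then with $v=0$ and for $\mathbb P$-a.e. $\omega$, $X^{(n)}\to0$ in $P^0_\omega$-probability.*

(c) *If the hypothesis of* (a) *fails, there is no $v$ for which $X^{(n)}$ converges to a nondegenerate Brownian motion, even under $\mathbb P^*$.*

The thresholds come from traps. The $\mathbb P^*$-probability that the walk makes $l$ round trips along a fresh edge, in the worst direction, is of order $l^{-\kappa}$. Our second result shows that traps affect only the clock.

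Fix a small $\delta>0$, specified in Section 2. Call $x$ *good* if $\omega(x,x+e)>\delta$ for all $e\in\mathcal V$, and *bad* otherwise. Let $\mathcal C$ be the set of sites lying in an infinite connected set of good sites. Let $0\le T_0<T_1<\cdots$ be the times at which $X$ is in $\mathcal C$, and let $Y_k=X_{T_k}$. Set

$$\beta=\tfrac14\quad\text{if }d=3,\qquad \beta=0\quad\text{if }d\ge4.$$

THEOREM 1.2. *Let $d\ge3$ and let the weights be arbitrary. There are a nonrandom vector $\widehat v$, which is zero for symmetric weights, and a nonrandom positive definite matrix $\widehat\Sigma$ such that the following hold.*

(a) *For $\mathbb P$-a.e. $\omega$, the process $n^{-1/2}(Y_{\lfloor nt\rfloor}-\lfloor nt\rfloor\widehat v)$ converges in law under $P^0_\omega$ to Brownian motion with covariance $\widehat\Sigma$. Moreover $\max_{T_k\le m\le T_{k+1}}|X_m-Y_k|=o(k^{1/2})$ a.s.*

(b) *For every $\varepsilon>0$ and $n\geq 1$,*

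$$\mathbb E\big(|E^0_\omega Y_n-n\widehat v|^2;\ 0\in\mathcal C\big)\le C_\varepsilon n^{2\beta+\varepsilon}.$$

REMARK 1.3. Suppose that all weights equal $a$. Then $\kappa=(4d-2)a$, so the reinforced walk has a nondegenerate diffusive limit exactly when $a>1/(4d-2)$. By symmetry $\widehat\Sigma$ is a multiple of the identity. Hence for every $a>0$ the quenched exit distribution of $X$ from a large Euclidean ball centered at $0$ converges, after rescaling, to the uniform distribution on the sphere.

Our treatment of traps is in the spirit of the work of Barlow and Deuschel [3] on conductances with infinite mean. There, too, traps destroy the moment which the $L^2$ theory of the corrector requires. Their remedy is to apply that theory to a sampled chain which does not feel the traps. The chain has unbounded jumps, which are controlled by percolation, and the original walk is recovered by a time change whose mean may be infinite. We sample at the visits to a percolation cluster, as was done for conductances in [1, 4, 18]. A different time change for Dirichlet environments is due to Bouchet [7], who showed that it improves the integrability of the invariant density.

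For reversible walks, a second moment for the jumps already bounds the energy of the corrector. Here it does not, and this is the main difficulty. Let $u_\lambda$ be the approximate corrector with mass $\lambda$, and let $\mathcal E(u_\lambda)$ be its energy. By resampling one site at a time we prove

$$\|u_\lambda\|_2\le C\lambda^{-\beta-\varepsilon}\big(1+\mathcal E(u_\lambda)^{1/2}\big).\tag{1.3}$$

The resolvent equation shows that halving $\lambda$ changes $\mathcal E(u_\lambda)^{1/2}$ by at most $\lambda^{1/2}(\|u_\lambda\|_2+\|u_{\lambda/2}\|_2)$. Since $\beta<1/2$, the relative changes are summable, whatever the constant in (1.3). This is why no small parameter is needed.

Resampling estimates for correctors are familiar in the reversible case [12]. They were used for the quenched mean of ballistic walks in [20], where regeneration times control the effect of a local change. Our final martingale approximation follows [11, 19].

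Section 2 describes $\mathcal C$ and the sampled walk. In Section 3 we show that the invariant density has all positive and negative moments on $\mathcal C$. Section 4 deduces a bound on the Green's function, and Section 5 proves (1.3) and the energy bound. The theorems are proved in Section 6, and Section 7 treats other i.i.d. environments.

Throughout, $|x|$ is the supremum norm and $B(x,n)=\{y:|y-x|\le n\}$. Constants $c,C$ may depend on $d$, the weights, $\delta$ and the exponents in the statement at hand. They never depend on $\lambda$.

**2. The good cluster and the sampled walk.** Paths and connectedness refer to nearest neighbour edges, and paths to infinity are self-avoiding. Sites with $|x-y|=1$ are called $*$-adjacent. Choose $\delta$ so that $3^d\,\mathbb P(0\text{ is bad})\le e^{-1}$. Then a given site starts a self-avoiding $*$-path of $m$ bad sites with probability at most $e^{-m}$.

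DEFINITION 2.1. An *$n$-shell* around $x$ is a connected subset of $\mathcal C\cap(B(x,2n)\setminus B(x,n))$ which meets every path from $x$ to infinity.

LEMMA 2.2. *The probability that there is no $n$-shell around $0$ is at most $Ce^{-cn}$. The set $\mathcal C$ is a.s. nonempty and connected.*

PROOF. We use two standard facts ([15], Lemma 2.23, and [26]). Let $S$ be finite, and let $S^\infty$ be the infinite component of its complement.

(i) If $S$ is $*$-connected, the sites of $S^\infty$ which are $*$-adjacent to $S$ form a connected set.

(ii) If $S$ is connected, the sites of $S^\infty$ which are adjacent to $S$ form a $*$-connected set.

Let $n\ge2$, and let $S$ be the union of $B(0,n)$ and the $*$-clusters of bad sites which meet $B(0,n+1)$. Outside an event of probability $(2n+3)^de^{-n}$ we have $S\subset B(0,2n-1)$. The set $\Gamma$ given by (i) is then connected, consists of good sites, lies in $B(0,2n)\setminus B(0,n)$, and meets every path from $0$ to infinity.

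Suppose that the good cluster containing $\Gamma$ is finite. By (ii) there is a $*$-connected set of bad sites containing $je_1$ and $-j'e_1$ for some $j,j'>n$. This has probability at most $\sum_{j>n}e^{-j}$, which proves the first assertion. By Borel–Cantelli there is an $n$-shell for every large $n$. It meets every infinite good cluster which meets $B(0,n)$, and the second assertion follows. $\square$

Take the least $n\ge1$ for which there is an $n$-shell around $0$, and put $r(0)=2n$. Let $\Gamma_0$ be the first such shell in a fixed ordering of the finite sets. Let $I_0$ be the component of $0$ in $\mathbb Z^d\setminus\Gamma_0$, and let $U_0=I_0\cup\Gamma_0$. Define $r(x),\Gamma_x,I_x,U_x$ by translation. All neighbours of $I_x$ lie in $U_x$, and

$$B(x,1)\subset I_x\subset U_x\subset B(x,r(x)),\qquad \mathbb P(r(x)\ge n)\le Ce^{-cn}.\tag{2.1}$$

LEMMA 2.3. (a) *The set $\mathcal C\cap U_x$ is connected.*

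(b) *The sets $\Gamma_0$, $I_0$ and $\mathcal C\setminus I_0$ do not depend on $\omega(0,\cdot)$.*

PROOF. (a) A good path from $\mathcal C\cap I_x$ to infinity stays in $I_x$ until it meets the connected set $\Gamma_x$.

(b) A good path from a shell around $0$ to infinity cannot visit $0$ after its last visit to that shell. So the family of shells around $0$ does not depend on $\omega(0,\cdot)$. A site outside $I_0$ is in $\mathcal C$ exactly when it starts a good path which avoids $I_0$ and either is infinite or ends in $\Gamma_0$. $\square$

A walk started in $I_x$ leaves this finite set through $\Gamma_x\subset\mathcal C$. So the times $T_k$ are finite, and $Y$ is a Markov chain on $\mathcal C$ whose kernel $K(x,\cdot)$ is supported in $U_x$. For $g:\mathcal C\to\mathbb R$ set

$$\bar g(x)=E^x_\omega g(Y_0),\quad x\in\mathbb Z^d,\qquad |\nabla g|(x)=\Big(\sum_yK(x,y)(g(y)-g(x))^2\Big)^{1/2},\quad x\in\mathcal C.$$

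Thus $\bar g$ extends $g$, and

$$Kg(x)=\sum_y\omega(x,y)\bar g(y),\qquad x\in\mathcal C.\tag{2.2}$$

Each value of $\bar g$ on $U_x$ is an average of values of $g$ on $\mathcal C\cap U_x$. Also $K(z,z')>\delta$ for neighbours $z,z'\in\mathcal C$. Join a maximum and a minimum of $g$ on $\mathcal C\cap U_x$ by a self-avoiding path in this set. We obtain, for any nondecreasing function $\Phi$,

$$\operatorname{osc}_{U_x}\Phi(\bar g)\le\delta^{-1/2}\sum_{z\in\mathcal C\cap U_x}|\nabla\Phi(g)|(z).\tag{2.3}$$

**3. An invariant measure for the sampled walk.** We quote four results on Dirichlet environments. Only the first is needed for Theorem 1.2.

THEOREM 3.1. (a) ([21], Lemma 1; see also [23].) *Let $\omega$ be the Dirichlet environment on the torus $(\mathbb Z/N\mathbb Z)^d$, $N\ge3$, and let $\mu^N$ be a positive stationary measure. Set $\check\omega(y,x)=\mu^N_x\omega(x,y)/\mu^N_y$. Then the vectors $(\check\omega(x,x-e))_{e\in\mathcal V}$ are i.i.d. Dirichlet with weights $(\alpha_e)$.*

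(b) ([21].) *The Green's function $G$ of $X$ satisfies $\mathbb E\,G(0,0)^s<\infty$ for $s<\kappa$.*

(c) ([22].) *If $\kappa\le1$, the chain $(\tau_{X_n}\omega)$ has no invariant probability which is absolutely continuous with respect to $\mathbb P$.*

(d) ([7, 30].) *If $\alpha_e>\alpha_{-e}$, then $X_n\cdot e\to+\infty$, $\mathbb P^*$-a.s.*

Let $\Omega_0=\{0\in\mathcal C\}$. The next proof combines time reversal with flows of finite energy, as in [7, 22].

PROPOSITION 3.2. *There is a measurable function $\mu(\omega)\in(0,\infty)$ such that, with $\mu_x=\mu(\tau_x\omega)$,*

$$\sum_x\mu_x\omega(x,y)=\mu_y\quad\text{a.s.},\qquad \mathbb E(\mu^t;\Omega_0)<\infty\quad\text{for every }t\in\mathbb R.\tag{3.1}$$

PROOF. We first work on the torus, with constants independent of $N$. Normalize $\mu^N$ so that $\psi=\log\mu^N$ has sum zero. Let $c_i=\mathbb E\log\omega(0,e_i)$, and set

$$\zeta_i(x)=\log\omega(x,x+e_i)-c_i,\qquad\check\zeta_i(x)=\log\check\omega(x,x-e_i)-c_i.$$

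Then

$$\nabla_i\psi(x):=\psi(x+e_i)-\psi(x)=\zeta_i(x)-\check\zeta_i(x+e_i).\tag{3.2}$$

By Theorem 3.1(a), each of $\zeta$ and $\check\zeta$ is an i.i.d. field of centered vectors, and the two fields have the same law. The logarithm of a Beta variable has an exponential moment. So there is $c_0>0$ such that $\mathbb Ee^{a\cdot\zeta(0)}\le e^{C|a|^2}$ for $|a|\le c_0$.

Let $A$ be a deterministic set of $m$ sites, let $h=1_A/m$, and put $\psi_A=\sum_xh(x)\psi(x)$. Solve $\sum_i\nabla_i^*\nabla_i\varphi=h-N^{-d}$ and put $\theta_i=\nabla_i\varphi$. Then

$$\psi_A=\sum_{x,i}\theta_i(x)\nabla_i\psi(x).$$

The Fourier transform of $h$, indexed by $k\in(2\pi/N)\mathbb Z^d\cap(-\pi,\pi]^d$, satisfies $|\widehat h|\le1$ and $N^{-d}\sum_k|\widehat h(k)|^2=1/m$. Use the first fact for $|k|\le m^{-1/d}$ and the second for the other $k$. Since $d\ge3$, this gives

$$\sum_{x,i}\theta_i(x)^2\le CN^{-d}\sum_{k\ne0}\frac{|\widehat h(k)|^2}{|k|^2}\le Cm^{-(d-2)/d}.$$

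By (3.2), Cauchy–Schwarz, and independence within each field,

$$\mathbb Ee^{t\psi_A}\le\exp\Big(Ct^2\sum_{x,i}\theta_i(x)^2\Big)\le C\qquad\text{if }|t|\le c\,m^{(d-2)/(2d)}.\tag{3.3}$$

Given $t$, fix $m$ so large that (3.3) applies. Let $F_m$ be the event that $0$ lies in a connected set of $m$ good sites. For good neighbours $x,y$ we have $\mu^N_y\ge\delta\mu^N_x$ and $\mu^N_x\ge\delta\mu^N_y$. So $|\psi(0)-\psi_A|\le m\log(1/\delta)$ for any such set $A$. There are at most $C^m$ possible sets, and summing (3.3) over them gives

$$\mathbb E(e^{t\psi(0)};F_m)\le C(t).\tag{3.4}$$

Now extend $(\omega,\psi)$ periodically to $\mathbb Z^d$. By (3.3) with $m=1$ these laws are tight as $N\to\infty$. Under a subsequential limit the pair is translation invariant, $\omega$ has law $\mathbb P$, and $e^\psi$ is a stationary measure for $\omega$. The bound (3.4) persists, because $F_m$ is open and depends on finitely many sites.

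Let $\mu=\mathbb E(e^{\psi(0)}\mid\omega)>0$. The identity in (3.1) follows by taking conditional expectations. The moment bounds follow from $\Omega_0\subset F_m$ and Jensen's inequality, applied for $t\ge1$ and $t\le0$. Finally, $\mu_x$ is finite on $\mathcal C$, and hence everywhere, since $\mu_x\omega(x,y)\le\mu_y$. $\square$

Normalize $\mu$ so that $\mathbb Q=\mu1_{\Omega_0}\mathbb P$ is a probability, and let $\mathbb Q^*=\mathbb Q\times P^0_\omega$. We write $\|\cdot\|_s$ for the norm of $L^s(\mathbb Q)$ or $L^s(\mathbb Q^*)$, and $\|\cdot\|_{s,\mathbb P}$ for that of $L^s(\mathbb P)$.

A function $F$ on $\Omega_0$ is extended by zero, and is identified with the field $F(x)=F(\tau_x\omega)$, $x\in\mathcal C$. In this way $KF$ and $|\nabla F|$ are functions on $\Omega_0$, and $K$ is the transition operator of the environment chain $Z_k=\tau_{Y_k}\omega$. By the $k$th *excursion* we mean the path $(X_{T_{k-1}+m}-Y_{k-1})$, $0\le m\le T_k-T_{k-1}$.

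LEMMA 3.3. *Almost surely $\sum_{x\in\mathcal C}\mu_xK(x,y)=\mu_y$ for all $y\in\mathcal C$. Under $\mathbb Q^*$, the pairs formed by $Z_{k-1}$ and the $k$th excursion are a stationary ergodic sequence. For $F\in L^2(\mathbb Q)$,*

$$\mathcal E(F):=\langle F,F-KF\rangle_{\mathbb Q}=\tfrac12\big\||\nabla F|\big\|_2^2.\tag{3.5}$$

PROOF. Each component $H$ of $\mathbb Z^d\setminus\mathcal C$ is finite, since $H\subset I_x$ for $x\in H$. Let $G_H$ be the Green's function of $X$ killed on leaving $H$. Solving the equations (3.1) on $H$ gives

$$\mu_z=\sum_{x\in\mathcal C,\ x'\in H}\mu_x\omega(x,x')G_H(x',z),\qquad z\in H.$$

Substituting this in (3.1) at $y\in\mathcal C$ proves the first assertion. Translation invariance of $\mathbb P$ then shows that $\mathbb Q$ is invariant for $Z$, and (3.5) follows.

Let $F$ be bounded with $KF=F$. Then $|\nabla F|=0$, so $F(\tau_x\omega)$ is constant on $\mathcal C$. This constant is a translation invariant function of $\omega$, and so is nonrandom. The pairs in the statement form a Markov chain whose next state depends on the present one only through $Z_k$. A bounded harmonic function of that chain therefore has the form $F(Z_k)$ with $KF=F$, and is constant. $\square$

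For a function $F$ of the environment write $F^\#=\sum_{z\in U_0}|F(\tau_z\omega)|$.

LEMMA 3.4. *If $1\le s<t<\infty$, then*

$$\|F\|_s\le C\|F\|_{t,\mathbb P},\qquad\|F1_{\Omega_0}\|_{s,\mathbb P}\le C\|F\|_t,\qquad\|F^\#\|_{s,\mathbb P}\le C\|F\|_{t,\mathbb P}.$$

PROOF. The first two bounds follow from Hölder's inequality and (3.1). For the third, let $1/q=1/s-1/t$. Then

$$\|F^\#\|_{s,\mathbb P}\le\sum_z\mathbb P(r(0)\ge|z|)^{1/q}\|F\|_{t,\mathbb P},$$

and the sum converges by (2.1). $\square$

Note that $T_0=0$ under $\mathbb Q^*$. Put $\widehat v=E_{\mathbb Q^*}Y_1$ and $\bar T=E_{\mathbb Q^*}T_1$.

LEMMA 3.5. *Under $\mathbb Q^*$, both $r(0)$ and $Y_1$ have all moments, and $\|T_1\|_s<\infty$ for $1\le s<\kappa$. If $\kappa\le1$, then $\bar T=\infty$.*

PROOF. The first assertion follows from $|Y_1|\le r(0)$ and Lemma 3.4.

Let $L=\sum_{z\in U_0}G(z,z)$. From any starting point the mean exit time of $X$ from $I_0$ is at most $L$. By the Markov property this time exceeds $j\lceil2L\rceil$ with probability at most $2^{-j}$. Hence $E^0_\omega T_1^s\le CL^s$ on $\Omega_0$. Theorem 3.1(b) and Lemma 3.4 give $\|L\|_s<\infty$ for $1\le s<\kappa$.

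If $\bar T<\infty$, then

$$F\mapsto\bar T^{-1}E_{\mathbb Q^*}\sum_{n<T_1}F(\tau_{X_n}\omega)$$

defines a probability which is absolutely continuous with respect to $\mathbb P$. It is invariant for $(\tau_{X_n}\omega)$, because $Z_0$ and $Z_1$ have the same law. So $\kappa>1$ by Theorem 3.1(c). $\square$

**4. Green's function bounds.** For $0<\lambda\le1$ let

$$G_\lambda(x,z)=\sum_{k\ge0}(1+\lambda)^{-k-1}K^k(x,z),\qquad x,z\in\mathcal C.$$

On $\Omega_0$ put $g=G_\lambda(\cdot,0)$ and $J_\lambda=\|\bar g\|_{\ell^2(\mathbb Z^d)}$, and let $J_\lambda=0$ off $\Omega_0$. The following bound uses no information about the drift of $Y$.

PROPOSITION 4.1. *For all $1\le q<\infty$ and $\varepsilon>0$,*

$$\|J_\lambda\|_{q,\mathbb P}\le C\lambda^{-\beta-\varepsilon}.$$

PROOF. By (2.1) and (3.1), the stationary field

$$W_z=r(z)+\sum_x|U_x|1_{\{z\in U_x\}}+(\mu_z+\mu_z^{-1})1_{\{z\in\mathcal C\}}$$

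has all moments. Fix $\eta\in(0,\frac12)$ and let $\Lambda=\sup_zW_z(1+|z|)^{-\eta}\ge2$. Bounding a high power of the supremum by a sum shows that $\Lambda$ has all moments. We work on $\Omega_0$.

*Step 1: distant sites.* If $y\in U_x$, then $|y-x|\le\Lambda(1+|x|)^{1/2}$, and so

$$\big|(1+|y|)^{1/2}-(1+|x|)^{1/2}\big|\le\Lambda.\tag{4.1}$$

Thus $P^x_\omega(Y_k=0)=0$ unless $k\ge|x|^{1/2}/\Lambda-2$. It follows that

$$\bar g(x)\le4\lambda^{-1}\exp\big(-\lambda|x|^{1/2}/(2\Lambda)\big).$$

Let $R=C_1(\Lambda/\lambda)^4$, where $C_1\geq 1$. For $|x|\ge R$ we get $\lambda^{-1}\bar g(x)\le4|x|^{1/2}\exp(-|x|^{1/4}/2)$. So if $C_1=C_1(d)$ is large,

$$\sum_{|x|\ge R}\bar g(x)\le1.\tag{4.2}$$

Also $U_x\subset B(0,2R)$ for $|x|\le R$, and

$$M:=\max_{|z|\le2R}W_z\le C\Lambda^3\lambda^{-4\eta}.\tag{4.3}$$

*Step 2: total mass.* By Lemma 3.3, $\sum_{z\in\mathcal C}\mu_zg(z)=\mu_0/\lambda$. Since $\bar g(x)\le\sum_{z\in\mathcal C\cap U_x}g(z)$,

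$$\sum_x\bar g(x)\le1+M^2\sum_{z\in\mathcal C}\mu_zg(z)\le2M^3/\lambda.\tag{4.4}$$

*Step 3: energy of truncations.* Let $t>0$ and $\Psi(a)=\int_0^a(s\wedge t)\,ds$. As $0\le\Psi''\le1$, for $a,b\ge0$ we have

$$\Psi'(a)(a-b)\ge\Psi(a)-\Psi(b)+\tfrac12(\Psi'(a)-\Psi'(b))^2.$$

Multiply the equation $(1+\lambda)g-Kg=1_{\{0\}}$ by $\mu\Psi'(g)$, sum over $\mathcal C$, and apply this inequality. All sums converge absolutely, since $g\in\ell^1(\mu)$ and $\Psi'\le t$. The terms in $\Psi$ cancel because $\mu K=\mu$. We obtain

$$\sum_{z\in\mathcal C}\mu_z|\nabla(g\wedge t)|(z)^2\le2t\mu_0.$$

Use (2.3) and Cauchy–Schwarz for the edges with an endpoint in $B(0,R)$, and (4.2) for the others. This gives

$$\sum_{x\sim y}(\bar g(x)\wedge t-\bar g(y)\wedge t)^2\le CM^2\sum_{z\in\mathcal C}\mu_z|\nabla(g\wedge t)|(z)^2+Ct\le CM^3t.\tag{4.5}$$

*Step 4: level sets.* Let $\nu=3$ if $d=3$, and $\nu=2$ if $d\ge4$. Since $2\nu\ge2d/(d-2)$, the Sobolev inequality on $\mathbb Z^d$ gives

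$$\|h\|_{\ell^{2\nu}}^2\le C\sum_{x\sim y}(h(x)-h(y))^2,\qquad h\in\ell^1(\mathbb Z^d).$$

Apply this to $\bar g\wedge t$. By (4.4) and (4.5), with $A=CM^3$,

$$\#\{x:\bar g(x)>t\}\le\min\{(A/t)^\nu,\ A/(\lambda t)\}.$$

In particular this set is empty when $t>A$. Therefore

$$J_\lambda^2\le2A^2\int_0^1\min\{s^{1-\nu},\lambda^{-1}\}\,ds.$$

The integral is at most $2\lambda^{-1/2}$ if $\nu=3$, and equals $1+\log(1/\lambda)$ if $\nu=2$. Now use (4.3) with $\eta$ small. $\square$

**5. Bounds on the approximate corrector.** We consider the increments

$$\xi_k=Y_k-Y_{k-1}-b_0-b_1(T_k-T_{k-1})\tag{5.1}$$

for two choices of the vectors $(b_0,b_1)$. The first is $(\widehat v,0)$, for arbitrary weights. The second is $(0,\widehat v/\bar T)$, and is used only when $\kappa>2$. In either case $E_{\mathbb Q^*}\xi_1=0$, and by Lemma 3.5 we can fix $p>2$ with $\|\xi_1\|_p<\infty$.

On $\Omega_0$ let $f=E^0_\omega\xi_1$ and $u_\lambda=\sum_{k\ge0}(1+\lambda)^{-k-1}K^kf$. In this section we treat one coordinate at a time, and so regard these functions as real valued. Invariance of $\mathbb Q$ and Jensen's inequality give

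$$(1+\lambda)u_\lambda-Ku_\lambda=f,\qquad E_{\mathbb Q}u_\lambda=0,\qquad\|u_\lambda\|_p+\big\||\nabla u_\lambda|\big\|_p\le C/\lambda.\tag{5.2}$$

Fix $\lambda$ and write $u=u_\lambda$. The extension $\bar u$ is a stationary field on $\mathbb Z^d$. Since $|\bar u(0)|\le u^\#$, Lemma 3.4 shows that $\bar u(0)\in L^2(\mathbb P)$.

Let $\omega'$ be obtained from $\omega$ by replacing $\omega(0,\cdot)$ with an independent copy. Primes denote objects computed in $\omega'$; in particular $\bar u'$ is the extension of $u'$ by the walk in $\omega'$.

LEMMA 5.1. *Almost surely,*

$$\|\bar u-\bar u'\|_{\ell^2(\mathbb Z^d)}\le C\big(|U_0|+J_\lambda^\#(\omega')\big)D,$$

*where $D=\big(|\nabla u|+\lambda|u|+|f|\big)^\#(\omega)+f^\#(\omega')$.*

PROOF. By Lemma 2.3(b), the sets $\Gamma=\Gamma_0$, $I=I_0$ and $U=U_0$ are the same in both environments, and $\mathcal C\setminus I=\mathcal C'\setminus I$. By (2.3),

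$$\operatorname{osc}_U\bar u+\lambda\max_U|\bar u|\le CD.\tag{5.3}$$

Restrict $\bar u$ to $\mathcal C'$ and extend it again using $\omega'$; that is, let $h(x)=E^x_{\omega'}\bar u(Y_0)$. A walk started outside $I$ must visit $\Gamma\subset\mathcal C\cap\mathcal C'$ before it enters $I$. Hence $h=\bar u$ outside $I$. On $U$, the values of $h$ are averages of values of $\bar u$ on $U$. Thus

$$|\bar u-h|\le CD\,1_I.\tag{5.4}$$

Let $w=\bar u-u'$ on $\mathcal C'$, and let $\rho=(1+\lambda)w-K'w$. By (2.2) and (5.2),

$$\rho(x)=(1+\lambda)\bar u(x)-\sum_y\omega'(x,y)h(y)-f'(x),\qquad x\in\mathcal C'.$$

If $x\in\mathcal C'\cap I$, its neighbours lie in $U$, and (5.3) gives $|\rho(x)|\le CD$.

If $x\in\mathcal C'\setminus I$, then $x\in\mathcal C$ and $\omega'(x,\cdot)=\omega(x,\cdot)$. The equation for $u$ at $x$ then gives

$$\rho(x)=f(x)-f'(x)+\sum_y\omega(x,y)(\bar u-h)(y).$$

On $\Gamma$ this is bounded by $CD$. Outside $U$ it vanishes. Indeed such a site has no neighbour in $I$, and the walk from it avoids $I$ up to time $T_1$, so that $f(x)=f'(x)$. We have shown that

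$$|\rho|\le CD\,1_U.\tag{5.5}$$

Iterating the equation for $w$ gives

$$w=\sum_{k<n}(1+\lambda)^{-k-1}(K')^k\rho+(1+\lambda)^{-n}(K')^nw.$$

The fields $\bar u$ and $\bar u'$ are stationary and integrable, so $w$ a.s. grows at most polynomially. By (4.1), the distance travelled by $Y$ in $n$ steps is at most polynomial in $n$. So the last term tends to zero pointwise, and

$$w=\sum_{z\in\mathcal C'\cap U}\rho(z)G'_\lambda(\cdot,z).$$

The extension of $w$ by the walk in $\omega'$ is $h-\bar u'$. By (5.5), its $\ell^2$ norm is at most $CD\,J^\#_\lambda(\omega')$. Together with (5.4) this proves the lemma. $\square$

PROPOSITION 5.2. *For every $\varepsilon>0$ and $0<\lambda\le1$,*

$$\|u_\lambda\|_2\le C\lambda^{-\beta-\varepsilon}\big(1+\mathcal E(u_\lambda)^{1/2}\big).$$

PROOF. Let $\omega^y$ be $\omega$ with the site $y$ resampled. The Efron–Stein inequality states that, for $F\in L^2(\mathbb P)$,

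$$\operatorname{Var}_{\mathbb P}F\le\tfrac12\sum_y\mathbb E(F(\omega)-F(\omega^y))^2.$$

Apply it to $F=\bar u(0)$, and translate $y$ to the origin in each term. This gives

$$\sigma^2:=\operatorname{Var}_{\mathbb P}\bar u(0)\le\tfrac12\,\mathbb E\|\bar u-\bar u'\|^2_{\ell^2(\mathbb Z^d)}.$$

By Proposition 4.1 and Lemma 3.4, the factor $|U_0|+J^\#_\lambda(\omega')$ has $L^q$ norm at most $C\lambda^{-\beta-\varepsilon}$ for every finite $q$. For $2<s<t<p$, Lemma 3.4 and (5.2) bound the $L^s$ norm of $D$ by $C(1+\||\nabla u|\|_t)$. So Lemma 5.1 and Hölder's inequality give

$$\sigma\le C\lambda^{-\beta-\varepsilon}\big(1+\big\||\nabla u|\big\|_t\big).$$

Now $\||\nabla u|\|_t\le\||\nabla u|\|_2^{1-\eta}\||\nabla u|\|_p^{\eta}$, where $\eta\to0$ as $t\downarrow2$. Choose $t$ with $\eta\le\varepsilon$. By (3.5) and (5.2),

$$\sigma\le C\lambda^{-\beta-2\varepsilon}\big(1+\mathcal E(u)^{1/2}\big).\tag{5.6}$$

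It remains to pass from $\mathbb P$ to $\mathbb Q$. We have $E_{\mathbb Q}u=0$, and $u=\bar u(0)$ on $\Omega_0$. Hence for $1\le s<2$, Lemma 3.4 gives

$$\|u\|_s\le2\|\bar u(0)-\mathbb E\bar u(0)\|_s\le C\sigma.$$

Take $s$ close to $2$ and interpolate with $\|u\|_p\le C/\lambda$. We obtain $\|u\|_2\le C\lambda^{-\varepsilon}(1+\sigma)$. Since $\varepsilon$ is arbitrary, (5.6) completes the proof. $\square$

We can now bound the energy. Write $\chi_j=u_{2^{-j}}$ for $j\ge0$.

THEOREM 5.3. *For every $\varepsilon>0$ and $j\ge0$,*

$$\mathcal E(\chi_j)\le C,\qquad\|\chi_j\|_2\le C2^{j(\beta+\varepsilon)},\qquad\mathcal E(\chi_{j+1}-\chi_j)^{1/2}\le C2^{-j/8}.$$

PROOF. Let $a_j=1+\mathcal E(\chi_j)^{1/2}$, which is finite by (5.2). The resolvent equation gives

$$(1-K)(\chi_{j+1}-\chi_j)=2^{-j}\chi_j-2^{-j-1}\chi_{j+1}.$$

Take the inner product with $\chi_{j+1}-\chi_j$, and use Proposition 5.2 with $\beta+\varepsilon=3/8$. Since $\mathcal E^{1/2}$ is a seminorm,

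$$|a_{j+1}-a_j|\le\mathcal E(\chi_{j+1}-\chi_j)^{1/2}\le2^{-j/2}\big(\|\chi_j\|_2+\|\chi_{j+1}\|_2\big)\le C2^{-j/8}(a_j+a_{j+1}).\tag{5.7}$$

For all large $j$ this implies $a_{j+1}\le(1+C'2^{-j/8})a_j$. The product of these factors converges, so $(a_j)$ is bounded. The other two assertions now follow from Proposition 5.2 and (5.7). $\square$

**6. Invariance principle.** From now on $\xi_k$, $f$ and $\chi_j$ are vector valued. Let $S_n=\xi_1+\dots+\xi_n$, for either choice in (5.1).

The measure $\mathbb Q$ is equivalent to $\mathbb P(\cdot\mid\Omega_0)$. So a statement about the walk from $0$ which holds for $\mathbb Q$-a.e. $\omega$ holds, for $\mathbb P$-a.e. $\omega$, from every starting point in $\mathcal C$. By the strong Markov property at $T_0$, it is enough to prove our limit theorems for $\mathbb Q$-a.e. $\omega$.

PROPOSITION 6.1. *For $\mathbb Q$-a.e. $\omega$, the process $n^{-1/2}S_{\lfloor nt\rfloor}$ converges in law under $P^0_\omega$ to a Brownian motion with nonrandom positive definite covariance.*

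PROOF. *Step 1: the martingale.* Let $\mathcal F_k$ be generated by $\omega$ and the walk up to time $T_k$. By (5.2),

$$\Delta^j_k=\xi_k+\chi_j(Z_k)-(1+2^{-j})\chi_j(Z_{k-1}),\qquad k\ge1,$$

are stationary martingale differences for $(\mathcal F_k)$ under $\mathbb Q^*$. Theorem 5.3 and (5.2) give

$$\|\Delta^{j+1}_1-\Delta^j_1\|_2\le C2^{-j/8},\qquad\|\Delta_1^j\|_p\le C2^j.$$

By interpolation, the differences $\Delta_k^{j+1}-\Delta_k^j$ are summable in $L^s$ for some $s>2$. So $\Delta^j_k$ converges a.s. and in $L^s$ to a martingale difference $\Delta_k$. This limit is a fixed function of $Z_{k-1}$ and the $k$th excursion.

By Lemma 3.3 and the ergodic theorem, a.s.

$$\frac1n\sum_{k\le n}E(\Delta_k\Delta_k^{\mathsf T}\mid\mathcal F_{k-1})\to\Sigma_0:=E_{\mathbb Q^*}\Delta_1\Delta_1^{\mathsf T}.$$

Likewise, for each integer $L$,

$$\frac1n\sum_{k\le n}E\big(|\Delta_k|^2;|\Delta_k|>L\mid\mathcal F_{k-1}\big)\to E_{\mathbb Q^*}\big(|\Delta_1|^2;|\Delta_1|>L\big).$$

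Letting $L\to\infty$ gives the conditional Lindeberg condition. These are the two hypotheses of the martingale functional central limit theorem ([14], Theorem VIII.3.33), and they hold under $P^0_\omega$ for $\mathbb Q$-a.e. $\omega$. So $n^{-1/2}\sum_{k\le nt}\Delta_k$ converges to Brownian motion with covariance $\Sigma_0$.

*Step 2: the remainder.* Let $R_n=S_n-\sum_{k\le n}\Delta_k$. For any $j$,

$$R_n=\sum_{k\le n}(\Delta^j_k-\Delta_k)+\chi_j(Z_0)-\chi_j(Z_n)+2^{-j}\sum_{k\le n}\chi_j(Z_{k-1}).$$

The terms of the first sum are orthogonal. Taking $n=2^j$, we get $\|R_{2^j}\|_2\le C2^{3j/8}$. Trivially $\|R_{2^j}\|_s\le C2^j$. So for $q>2$ close enough to $2$ we have $\|R_{2^j}\|_q\le C2^{j/q}$.

Each interval $(0,n]$ with $n\le2^m$ is a disjoint union of dyadic intervals, at most one of each length. As $R$ has stationary increments,

$$\Big\|\max_{n\le2^m}|R_n|\Big\|_q\le\sum_{j=0}^m2^{(m-j)/q}\|R_{2^j}\|_q\le C(m+1)2^{m/q}.$$

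By Borel–Cantelli, $R_n=o(n^{1/2})$ $\mathbb Q^*$-a.s. This proves the convergence.

*Step 3: nondegeneracy.* Suppose that $a\cdot\Delta_1=0$ a.s. for some $a\in\mathbb R^d$, and let $\phi_j=a\cdot\chi_j$. By Theorem 5.3, $2^{-j}\chi_j\to0$ a.s. A single step between neighbours $x,y\in\mathcal C$ is an excursion of positive probability. Hence a.s., for all such $x,y$,

$$\phi_j(y)-\phi_j(x)\to a\cdot(b_0+b_1)-a\cdot(y-x).$$

Exchanging $x$ and $y$ shows that $a\cdot(b_0+b_1)=0$. Since $\mathcal C$ is connected, $\phi_j(y)-\phi_j(x)\to-a\cdot(y-x)$ for all $x,y\in\mathcal C$. Therefore

$$\bar\phi_j(e_i)-\bar\phi_j(0)\to-a\cdot\big(E^{e_i}_\omega Y_0-E^0_\omega Y_0\big),\qquad\mathbb P\text{-a.s.}$$

The left side is bounded in $L^{3/2}(\mathbb P)$, by (2.3), Lemma 3.4 and the energy bound in Theorem 5.3. So we may take expectations. By stationarity the left side has mean $0$ and the right side has mean $-a\cdot e_i$. Thus $a=0$. $\square$

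PROOF OF THEOREM 1.2. The convergence in (a) is Proposition 6.1 with $(b_0,b_1)=(\widehat v,0)$. Between times $T_k$ and $T_{k+1}$ the walk stays within distance $r(Y_k)$ of $Y_k$. The sequence $r(Y_k)$ is stationary and square integrable under $\mathbb Q^*$, so it is $o(k^{1/2})$ a.s.

By the ergodic theorem $Y_k/k\to\widehat v$, $\mathbb P^*$-a.s. For symmetric weights $Y$ and $-Y$ have the same law under $\mathbb P^*$, so $\widehat v=0$.

For (b), let $F_n=E^0_\omega Y_n-n\widehat v$ on $\Omega_0$. By (5.2),

$$F_n=\sum_{k<n}K^kf=\chi_j-K^n\chi_j+2^{-j}\sum_{k<n}K^k\chi_j.$$

Choose $j$ with $n\le2^j<2n$. Theorem 5.3 gives $\|F_n\|_2\le Cn^{\beta+\varepsilon}$, while $\|F_n\|_p\le Cn$. Interpolate to an exponent slightly above $2$, and apply Lemma 3.4. $\square$

PROOF OF THEOREM 1.1. For $n\ge T_0$ let $k(n)=\max\{k:T_k\le n\}$. By the ergodic theorem and Theorem 1.2, a.s.

$$\frac{k(n)}n\to\frac1{\bar T},\qquad X_n-Y_{k(n)}=o(n^{1/2}),\qquad\frac{X_n}n\to\frac{\widehat v}{\bar T},\tag{6.1}$$

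where $1/\infty=0$. In particular $k(\lfloor nt\rfloor)/n\to t/\bar T$ locally uniformly in $t$.

Suppose that the weights are symmetric, and take $v=0$. Composing the convergence in Theorem 1.2(a) with this time change shows that $X^{(n)}$ converges to Brownian motion with covariance $\widehat\Sigma/\bar T$. By Lemma 3.5, $\bar T<\infty$ exactly when $\kappa>1$. This proves (b) and the symmetric case of (a).

Next suppose that $\kappa>2$. Let $v=\widehat v/\bar T$, and take $(b_0,b_1)=(0,v)$ in (5.1). The increments $T_{k+1}-T_k$ are stationary and square integrable, and hence are $o(k^{1/2})$ a.s. So

$$X_n-nv=S_{k(n)}+o(n^{1/2})\qquad\text{a.s.}$$

Proposition 6.1 and the same time change complete the proof of (a).

For (c), suppose that for some $v$ the process $X^{(n)}$ converges under $\mathbb P^*$ to a nondegenerate Brownian motion. By (6.1), $X_n/n\to v$ a.s.

If $v=0$, then $\mathbb P^*(X_n\cdot e<0)\to\frac12$ for each $e\in\mathcal V$. By Theorem 3.1(d) the weights are symmetric, and by (b) we have $\kappa>1$.

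It remains to exclude the case $v\ne0$, $\kappa\le2$. Choose $e\in\mathcal V$ with $v\cdot e>0$. Choose $e'\in\mathcal V$ attaining the maximum in (1.1), with $e'\cdot e\ge0$. Let $H_j$ be the first time $m$ at which $X_m\cdot e=2j$, so that $H_j/j\to2/(v\cdot e)$ a.s. Put $l=\lceil n^{1/2}\rceil$. Let $A_j$ be the event that, immediately after time $H_j$, the walk makes $l$ round trips between $X_{H_j}$ and $X_{H_j}+e'$.

Neither of these sites is visited before $H_j$, and $\omega(0,e')$ has the Beta law with parameters $(\alpha_{e'},\bar\alpha-\alpha_{e'})$. Hence

$$\mathbb P^*(A_j\mid X_m,\ m\le H_j)=\mathbb E\big[\omega(0,e')^l\big]\,\mathbb E\big[\omega(0,-e')^l\big]\ge cl^{-\kappa}\ge c'/n.$$

The event $A_j$ is determined by the path up to $H_{j+1}$. So $\mathbb P^*(\bigcup_{j\le n}A_j)\ge1-e^{-c'}$. Also $H_{n+1}\le Cn$ with probability tending to one. When both events occur, $X^{(n)}$ moves a distance at least $2|v|$ in a subinterval of $[0,C]$ of length $2l/n$. Since $2l/n\to0$, this contradicts convergence to a continuous process. $\square$

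**7. General i.i.d. environments.** In the proof of Theorem 1.2 the Dirichlet law was used only to obtain Proposition 3.2. The other arguments need only independence of the sites and positivity of the transition probabilities. They therefore prove the following criterion.

THEOREM 7.1. *Let $d\ge3$, and let $\omega$ be an i.i.d. nearest neighbour environment with $\omega(0,e)>0$ a.s. for all $e\in\mathcal V$. Choose $\delta$ as in Section 2, and suppose that some positive function $\mu$ satisfies* (3.1). *Then assertions* (a) *and* (b) *of Theorem 1.2 hold for some nonrandom $\widehat v$ and some nonrandom positive definite $\widehat\Sigma$.*

REMARK 7.2. For a uniformly elliptic environment we can choose $\delta$ so that $\mathcal C=\mathbb Z^d$ and $Y=X$. Thus for $d\ge3$ the quenched invariance principle holds whenever the environment seen from the particle has an invariant density with all positive and negative moments.

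REMARK 7.3. For symmetric Dirichlet weights with $\kappa<1$, Theorem 1.2 identifies the limiting path but not its clock. By analogy with [2] one expects $n^{-\kappa/2}X_{\lfloor nt\rfloor}$ to converge to a fractional kinetics process; we do not prove this. Our method says nothing about $d=2$, where the proofs of Propositions 3.2 and 4.1 both fail.
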